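\documentclass[10pt]{amsart}
\usepackage[hmargin=3.3cm,vmargin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[authoryear,round]{natbib}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\Lk}{Lk}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\SC}{\mathfrak S}
\newcommand{\RR}[1]{R\langle #1\rangle}

\title{Homology of Torelli groups in degree $g-1$ with Noetherian coefficients}
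\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Torelli group, Johnson filtration, finiteness properties, complex of cycles}
\subjclass[2020]{57K20, 20J05, 57M07}

\begin{document}

\begin{abstract}
We prove that for $g\geq 3$, every subgroup of finite index in the genus $g$ Torelli group has finitely generated integral homology in degrees $k\leq g-1$. In the same degrees, every finite-dimensional representation of the Torelli group in characteristic zero has finite-dimensional homology, and the homology of each term of the Johnson filtration is finitely generated over the group ring of the corresponding nilpotent quotient. These statements come from one finiteness theorem, for homology with coefficients in a Noetherian ring on which the mapping class group acts. Both the range and the coefficients improve on theorems of Gaifullin.
\end{abstract}

\maketitle

\section{Introduction}

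The \emph{Torelli group} $\I_g$ is the kernel of the action of the mapping class group $\Mod_g$ of a closed oriented surface of genus $g$ on its first homology. Being of infinite index, it need not share the finiteness properties of $\Mod_g$. It is an old problem to decide in which degrees its homology is finitely generated, and how many skeleta of a classifying space can be taken finite; see \citep[Problem 2.9]{kirby} and \citep[Problem 5.11]{farb}.

In high degrees the answer is negative. The group $\I_2$ is free of infinite rank \citep{mess}. The cohomological dimension of $\I_g$ is $3g-5$, and $H_k(\I_g)$ is infinitely generated for $2g-3\leq k\leq 3g-5$ \citep{bbm,gaifullin18}.

In low degrees it is positive. The group $\I_g$ is finitely generated for $g\geq 3$ \citep{johnson}. After work of Minahan and Putman on $H_2(\I_g;\Q)$, it was shown in \citep{gaifullin26a} that $H_k(\I_g)$ is finitely generated for all $k\leq g-2$, and in \citep{gaifullin26b} that the same holds for $H_2(\I_3)$. These are statements about constant coefficients, and such statements do not in general pass to local systems or to subgroups of finite index.

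Our main result, Theorem \ref{main}, is that for every $g\geq 3$ and $k\leq g-1$,
$$H_k(\I_g;R)\ \text{ is a finitely generated $R$-module.}$$
Here $R$ is any Noetherian ring with an action of $\Mod_g$ and an equivariant homomorphism $\I_g\to R^\times$, through which $\I_g$ acts by conjugation. The three assertions of the abstract follow by taking for $R$ a group ring, or a ring of matrix-valued functions on a representation variety (Corollary \ref{corollary}). The hypothesis $g\geq3$ is necessary by Mess's theorem.

The outer frame of the proof is Gaifullin's. Since $\Sp(2g,\Z)$ is boundedly generated, it is enough to control the action of a single transvection $T_x$. For $k\leq g-2$ this is done with the complex of curves in the homology class $x$, which is $(g-3)$-acyclic by \citep{minahan}. That complex has dimension $g-2$, so in the next degree we replace it with the part of the complex of cycles of \citep{bbm} where the curves span a subgroup of rank at most two. This larger complex is $(g-2)$-acyclic (Theorem \ref{connectivity}).

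The price is that $T_x$ is no longer represented by a central element of every cell stabilizer. We deal with the new cells through two results on surfaces with boundary, Theorems \ref{centre} and \ref{twoboundary}. In both, part of the homology is shown to be finitely generated over a nilpotent group and also to be a torsion module. Symplectic symmetry then forces it to be much smaller.

We do not prove that $\I_g$ is of type $FP_{g-1}$, which would imply our theorem, and we have no result in the degrees $g\leq k\leq 2g-4$. See Remark \ref{nextdegree}.

\subsection{Conventions} Homology is integral unless coefficients are indicated, and modules over rings are right modules. Surfaces are compact and oriented, mapping classes fix the boundary, and $P\setminus\sigma$ is $P$ cut along $\sigma$. We write $T_c$ for the Dehn twist about a curve $c$, and $T_x$ for the transvection in a homology class $x$. A space is \emph{$m$-acyclic} if its reduced homology vanishes in degrees $\leq m$. We use that mapping class groups, surface braid groups and $\Sp(2g,\Z)$ are of type $FP_\infty$.

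\section{Coefficient rings and locally finite actions}

\subsection{Crossed products}

Let $I$ be a normal subgroup of a group $G$. A \emph{coefficient ring} for $(G,I)$ is a left and right Noetherian ring $R$ with an action of $G$ and an equivariant homomorphism $\rho\colon I\to R^\times$, such that each $\gamma\in I$ acts as conjugation by $\rho(\gamma)$. For $I\subset G_1\subset G$, let $\RR{G_1}$ be the quotient of the skew group ring $R\rtimes G_1$ by the relations $\gamma=\rho(\gamma)$. It is a crossed product of $R$ with $G_1/I$, and so it is Noetherian when $G_1/I$ is polycyclic. By Shapiro's lemma,
$$H_k(I;R)=H_k(G_1;\RR{G_1}),$$
which makes this group an $\RR{G_1}$-module.

Suppose that $G_1/I$ is polycyclic, that $I\subset G_0\lhd G_1$, and that $f\in G_1$ is central modulo $G_0$. We say that $f$ is \emph{locally finite over $G_0$} on an $\RR{G_1}$-module $V$ if every $v\in V$ lies in a finitely generated $\RR{G_0}$-submodule stable under $f^{\pm1}$. This depends only on the coset $fG_0$, and it can be checked on generators of $V$. The locally finite elements form a subgroup.

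By a \emph{Serre class} we mean a class of modules closed under subquotients, extensions and direct sums. Since our rings are Noetherian, the modules on which a given $f$ is locally finite form a Serre class.

Fix a Serre class $\SC$ of $\RR{G_1}$-modules. A group $D$ with a homomorphism to $G_1$ is \emph{$d$-small} if $H_q(D;\RR{G_1})\in\SC$ for $q<d$, and \emph{small} if this holds for all $q$.

\begin{lem}\label{small}
\begin{enumerate}[\normalfont(i)]
\item Let $D_0\lhd D$ be $d$-small. Let $C$ be a bounded below complex of $D$-modules, free over $\Z$, on which $D_0$ acts trivially and whose homology vanishes below degree $l$. Then $H_k(D;C\otimes\RR{G_1})\in\SC$ for $k<d+l$. In particular $D$ is $d$-small.
\item If $D$ is $d$-small and $D\to G_1$ has central, finitely generated free abelian kernel, then the image of $D$ is $d$-small.
\item Let $D$ act on an $(m-1)$-acyclic cell complex, with each cell fixed pointwise by its stabilizer. If the stabilizers of $p$-cells are $(m+1-p)$-small for all $p$, then $D$ is $(m+1)$-small.
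\item Let $z\in D$ map to an element $f$ of infinite order modulo $I$, and suppose that $\SC$ contains all modules on which $f$ is locally finite over $G_0$. Then $D$ is $1$-small. If $z$ is central, $D$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
If a group acts $\RR{G_1}$-linearly on a module in $\SC$, then its homology groups are subquotients of direct sums of copies of the module, so they lie in $\SC$. Given this, (i) and (ii) follow from the Hochschild--Serre spectral sequence, using induction on $d$ in (ii), and (iii) follows from the spectral sequence of the action.

In (iv), the homology of $\langle z\rangle$ is concentrated in degree $0$, where it is generated by an element fixed by $f$. So $\langle z\rangle$ is small. Now use the surjection on $H_0$, respectively part (i).
\end{proof}

\subsection{Two finiteness criteria}

The first criterion exploits symmetry, in the spirit of the treatment of characteristic varieties in \citep{dimcapapadima}. We call an $\RR{G_1}$-module \emph{equivariant} if $G$ acts on it compatibly with its conjugation action on $\RR{G_1}$.

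\begin{lem}\label{spread}
Suppose that $G_0$ and $G_1$ are normal in $G$ and that $G_1/G_0$ is free abelian. Let $H\cong\Z^{2h}$, $h\geq1$, be a subgroup of $G_1/G_0$ on which $G$ acts through a surjection onto $\Sp(2h,\Z)$. Let $\SC$ be a $G$-invariant Serre class. Suppose that an equivariant module $V$ has a finite filtration by $\RR{G_1}$-submodules such that, on each factor not in $\SC$, some nonzero element of $H$ is locally finite over $G_0$. Then $V$ has a finite filtration such that, on each factor not in $\SC$, all of $H$ is locally finite over $G_0$.
\end{lem}

\begin{proof}
Let $H_1,\ldots,H_m$ be the subgroups of $H$ consisting of the elements which are locally finite on the respective factors not in $\SC$. They are nonzero and saturated. By Zariski density there is a $\gamma\in G$ with $\gamma H_j\not\subset H_i$ for all $j$ and all $i$ with $H_i\neq H$. Take a common refinement of the filtration and its $\gamma$-translate. On each of its factors not in $\SC$, some $H_i+\gamma H_j$ is locally finite. The smallest rank has thus increased, unless it was already $2h$.
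\end{proof}

The second criterion is a form of Bernstein's inequality. The last step of its proof is the geometric lemma of \citep{bieristrebel}.

\begin{lem}\label{bernstein}
Let $I\subset G_0\lhd G_1$ with $G_1/G_0$ abelian, and suppose that $G_0/I$ is free abelian, central in $G_1/I$, and generated by $z_1,\ldots,z_m$. Let $V$ be an $\RR{G_1}$-module such that for each $i$, one of the following holds:
\begin{enumerate}[\normalfont(a)]
\item $z_i$ is locally finite over $I$;
\item two elements $e_i,e_i'\in G_1$ are locally finite over $G_0$, and their commutator is a nonzero power of $z_i$ modulo $I$.
\end{enumerate}
Then all of $G_0$ is locally finite over $I$ on $V$.
\end{lem}

\begin{proof}
Put $A=\RR{G_0}$, a ring graded by $G_0/I$. Every element of $V$ lies in a submodule $FA$, with $F$ a finite set, which is stable under all the $e_i^{\pm1}$ and $e_i'^{\pm1}$. We claim that
\begin{equation}\label{tame}
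F\subset F\cdot A_{\xi>0}\qquad\text{for every nonzero homomorphism }\xi\colon G_0/I\to\mathbf R.
\end{equation}
Choose $i$ with $\xi(z_i)\neq0$. We may assume that $\xi(z_i)>0$.

In case (a), the increasing sequence of $R$-modules $\sum_{k\geq-n}Fz_i^kR$ becomes stationary, and \eqref{tame} follows.

In case (b), there is a constant $C$ such that $e_i^{\pm1}$ and $e_i'^{\pm1}$ map $F$ into $F\cdot A_{\xi\geq-C}$. Conjugation preserves the grading, so a commutator $w$ of $e_i^n$ and $e_i'^n$ maps $F$ into $F\cdot A_{\xi\geq-4Cn}$. Taken in the appropriate order it has $\xi(w)\leq-n^2\xi(z_i)$. Multiplying by $w^{-1}$ gives \eqref{tame} when $n$ is large.

By compactness of the unit sphere, finitely many systems of relations \eqref{tame} serve for all $\xi$ of norm one, with a uniform positive margin. Apply them with $\xi=-\langle z,\cdot\rangle/|z|$ for a Euclidean inner product on $G_0/I$. When $|z|$ is large they express $Fz$ in terms of sets $Fz'$ with $|z'|<|z|$. So $FA$ is finitely generated over $R$.
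\end{proof}

\subsection{Forgetting the boundary}\label{forget}

Let $P$ be a connected surface of genus $h$, possibly closed. Let $\Sigma$ be obtained by capping its boundary with discs, put $H=H_1(\Sigma)$, and let $\partial\subset H_1(P)$ be the span of the boundary classes. We have normal subgroups
$$\I(P)\subset Z(P)\subset U(P)\subset\Mod(P).$$
The groups $U(P)$ and $Z(P)$ consist of the classes acting trivially on $H$ and on $H_1(P)$, respectively. The group $\I(P)$ consists of those $f$ such that $f\alpha-\alpha\in H_1(P)$ vanishes for every $\alpha\in H_1(P,\partial P)$. The following facts are standard; compare \citep{putman}.
\begin{enumerate}
\item The group $Z(P)/\I(P)$ is the lattice of symmetric tensors in $\partial\otimes\partial$, and it is central in $\Mod(P)/\I(P)$. A twist about a curve of class $x\in\partial$ gives the element $T_x=x\otimes x$. The lattice is generated by those $T_x$ for which $x$ is a sum of one or two boundary classes.
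\item We have $U(P)/Z(P)\cong\partial\otimes H$. Lifts of $x\otimes a$ and $x\otimes a'$ have commutator $T_x^{\pm2\langle a,a'\rangle}$ modulo $\I(P)$.
\item If $P'\subset P$ is an essential subsurface, then $\I(P')$ maps to $\I(P)$. A coefficient ring for $(\Mod(P),\I(P))$ is therefore also one for $(\Mod(P'),\I(P'))$.
\end{enumerate}

Fix such a coefficient ring $R$. Let $B$ be the kernel of $\Mod(P)\to\Mod(\Sigma)$, so that $U(P)/B=\I(\Sigma)$. There is a spectral sequence of equivariant $\RR{U(P)}$-modules
\begin{equation}\label{HS}
E^2_{j,q}=H_j(\I(\Sigma);\HH_q)\Longrightarrow H_{j+q}(\I(P);R),\qquad \HH_q=H_q(B;\RR{U(P)}).
\end{equation}
Each $\HH_q$ is finitely generated, as $B$ is of type $FP_\infty$. The next proposition is the argument of \citep{gaifullin26a}, with local finiteness in place of unipotence.

\begin{prop}\label{tool} Let $h\geq2$.
\begin{enumerate}[\normalfont(i)]
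\item Suppose that $E^2_{i,q}$ is finitely generated over $\RR{U(P)}$ for $i<j$, and that $T_y$ is locally finite over $U(P)$ on $E^2_{j,q}$ for every primitive $y\in H$. Then $E^2_{j,q}$ is finitely generated over $\RR{U(P)}$.
\item The module $E^2_{j,q}$ is finitely generated over $\RR{U(P)}$ for all $j\leq h-2$ and all $q$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $A=\RR{U(P)}$ and $A'=\RR{\Mod(P)}$, a crossed product of $A$ with $\Sp(H)$. By Shapiro's lemma,
$$E^2_{j,q}=H_j(\Mod(\Sigma);\HH_q\otimes_AA').$$
This is the homology of a complex of $A'$-modules of type $FP_\infty$. An $A'$-module which is finitely generated over $A$ is also of type $FP_\infty$, because $\Sp(H)$ is. Under the first hypothesis of (i), $E^2_{j,q}$ is therefore generated over $A'$ by a finite set $F$.

By \citep{tavgen}, $\Sp(H)$ is a product of finitely many root subgroups. A short root element has the form $T_{a+b}^nT_a^{-n}T_b^{-n}$, so $\Sp(H)=\langle T_{y_1}\rangle\cdots\langle T_{y_L}\rangle$ for some primitive vectors $y_i$. Applying local finiteness $L$ times, we see that all translates of $F$ lie in one finitely generated $A$-submodule. This proves (i).

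For (ii), let $G_y\subset\Mod(P)$ be the preimage of $\langle T_y\rangle$, so that $E^2_{j,q}=H_j(G_y/B;\HH_q\otimes_A\RR{G_y})$. The group $G_y/B$ acts on the complex of curves of class $y$ in $\Sigma$, which is $(h-3)$-acyclic by \citep{minahan} or Theorem \ref{connectivity}. The stabilizer of a simplex fixes each of its curves $c$, since it acts trivially on $y^\perp/y$. Thus $T_c$ is central in it.

The homology of $\langle T_c\rangle$ with the above coefficients is $\HH_q$, in degree $0$, which is finitely generated over $A$. As in Lemma \ref{small}, $T_y$ is then locally finite on the homology of each stabilizer, and hence on $E^2_{j,q}$ for $j\leq h-2$. Now apply (i) inductively.
\end{proof}

\section{Surfaces with boundary}

We keep the notation of Subsection \ref{forget}.

\subsection{The action of the centre}

\begin{thm}\label{centre}
If $P$ has genus $h\geq1$, then $Z(P)$ is locally finite over $\I(P)$ on $H_k(\I(P);R)$ for $k\leq h+1$.
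\end{thm}

\begin{rem}\label{use}
We shall use results of this kind as follows. Let $P'$ be a subsurface of an ambient surface. Let $f\in\Mod(P')$ have an image in the ambient group $G_1$ which satisfies the hypotheses of Lemma \ref{small}(iv), and put $D_0=\langle\I(P'),f\rangle$. Then
$$H_q(D_0;\RR{G_1})=H_q(\I(P');R)\otimes_{\RR{D_0}}\RR{G_1}.$$
So if $f$ is locally finite over $\I(P')$ on $H_q(\I(P');R)$ for $q<d$, then $D_0$ is $d$-small, and so is its image by Lemma \ref{small}(ii). When $f\in Z(P')$, the group $D_0$ is moreover normal in $\Mod(P')$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{centre}]
Boundary twists are central in $\Mod(P)$, hence locally finite. They generate $Z(P)/\I(P)$ if $P$ has at most three boundary circles, so we assume that it has at least four. We use induction on $h$.

Choose two boundary circles, let $x$ be the sum of their classes, and let $O$ be the set of remaining circles. Let $\SC_x$ be the Serre class of $\RR{U(P)}$-modules generated by those on which either $T_x$ is locally finite over $\I(P)$, or a nonzero element of $x\otimes H$ is locally finite over $Z(P)$.

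\emph{Step 1: if a finitely generated equivariant module lies in $\SC_x$ for every choice of two circles, then $Z(P)$ is locally finite over $\I(P)$ on it.}

By Lemma \ref{spread}, the module has a finite filtration on each factor of which either $T_x$ is locally finite over $\I(P)$, or all of $x\otimes H$ is locally finite over $Z(P)$. Take a common refinement for all $x$, and apply Lemma \ref{bernstein} to its factors.

\emph{Step 2: the group $U(P)$ is $(h+2)$-small for $\SC_x$.}

Put a point on each of the two circles, and let $X$ be the complex of nonseparating systems of arcs joining these points. It is $(2h-1)$-acyclic by \citep{harer} or Lemma \ref{arcs}, and $2h-1\geq h$. By Lemma \ref{small}(iii), we should show that the stabilizer $D\subset U(P)$ of a system of $j$ arcs is $(h+3-j)$-small.

The cut surface $P'$ has genus $h'$, and it has $n\leq j$ boundary circles $a_1,\ldots,a_n$ besides $O$. From $2h'+n=2h+2-j$ we get $h+3-j\leq h'+2$. There are three cases.

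If $n=1$, then $T_{a_1}$ is central in $D$ and represents $T_x$. So $D$ is small.

If $n\geq2$ and $h'\geq1$, then $h'<h$. The twist $f$ about a curve in $P'$ separating $O$ from the $a_i$ lies in $Z(P')$ and represents $T_x$. By induction and Remark \ref{use}, $D$ is $(h'+2)$-small.

If $n\geq2$ and $h'=0$, we need $D$ to be $2$-small. Consider the bipartite graph whose vertices are the curves $c\subset P'$ enclosing exactly $O$, and the curves $d$ enclosing exactly $O$ and one $a_i$. Edges are given by disjointness.

This graph is connected. To see it, place the boundary circles of $P'$ in convex position, with those of $O$ consecutive. The group $\Mod(P')$ is transitive on the curves $c$. It is generated by the boundary twists and the twists about convex hulls of two circles. Each generator fixes the convex curve around $O$, or one of its neighbours, the convex curves around $O\cup a_i$.

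The stabilizer in $D$ of a vertex $c$, or of an edge containing it, has the central element $T_c$, which represents $T_x$. The stabilizer of $d$ has the central element $T_dT_{a_i}^{-1}$, whose image in $\partial\otimes H$ is $\pm x\otimes[a_i]$. This is nonzero since $n\geq2$. So $D$ is $2$-small.

\emph{Step 3: the group $B$ is $3$-small for $\SC_x$.}

We let $B$ act on $X$, which is $1$-acyclic. The stabilizer of a vertex has the central element $T_{a_1}$. For an edge we have $n=2$, the curves $a_1,a_2$ are isotopic in $\Sigma$, and the stabilizer has the central element $T_{a_1}T_{a_2}^{-1}$, with image $\pm x\otimes[a_1]$. So both stabilizers are small. The stabilizer of a triangle contains the twist about a curve which cuts off $O$ in a genus zero subsurface of $P'$. This twist represents $T_x$, so that stabilizer is $1$-small.

We can now conclude. By Steps 1 and 3, $Z(P)$ is locally finite on $\HH_q$ for $q\leq2$, and hence on the rows $q\leq2$ of \eqref{HS}. If $q\geq3$ and $j+q\leq h+1$, then $j\leq h-2$, so $E^\infty_{j,q}$ is finitely generated by Proposition \ref{tool}. It lies in every $\SC_x$ by Step 2, and Step 1 applies again.
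\end{proof}

\subsection{Two boundary components}

\begin{thm}\label{twoboundary}
If $P$ has genus $h\geq2$ and two boundary circles, then every element of $U(P)$ is locally finite over $\I(P)$ on $H_k(\I(P);R)$ for $k\leq h$.
\end{thm}

\begin{proof}
The group $Z(P)/\I(P)$ is generated by a boundary twist. So it suffices to prove that $U(P)/Z(P)\cong H$ is locally finite over $Z(P)$. Call an element of $U(P)$ \emph{live} if its image in $H$ is nonzero. Let $\SC$ be the Serre class of $\RR{U(P)}$-modules generated by those on which some live element is locally finite over $Z(P)$. Homology in this proof has coefficients in $\RR{U(P)}$.

We regard the boundary circles as framed points $u,v\in\Sigma$. Then $B=\pi_1F(\Sigma)$, where $F$ denotes the space of ordered pairs of distinct framed points. The map $B\to H$ is the class of the loop traced by $u$ minus that traced by $v$.

Let $\Cut(\cdot)$ be the complex of nonseparating systems of closed curves. On a surface of genus $h$, with or without boundary, it is $(h-2)$-connected \citep{harer}. The lifts to $\Cut(P)$ of a simplex $\sigma$ of $\Cut(\Sigma)$ form a single $B$-orbit, with stabilizer $B_\sigma=\pi_1F(\Sigma\setminus\sigma)$. The spaces $F(\Sigma\setminus\sigma)$ are aspherical.

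\emph{Step 1: the groups $B$ and $B_\sigma$ are $2$-small.}

Suppose first that $\sigma$ has $h$ curves, so that $\Sigma\setminus\sigma$ is a sphere with $2h\geq4$ holes. Place $u$, $v$ and the holes in convex position, with at least two holes on each side of the segment $uv$. Let $u_i$ and $v_i$ be the braids which move $u$, respectively $v$, along a straight segment and around the $i$th hole. They are live. Together with the two central framing twists they generate $B_\sigma$; the loop of $u$ around $v$ is not needed, since we are on a sphere.

The braids $u_i$ and $v_j$ commute when their segments are disjoint. This happens for all pairs of holes on opposite sides of $uv$, and for some pair on the same side. So the commutation graph is connected. The right-angled Artin group of a spanning tree is an iterated amalgam of small groups $\Z^2$ over small groups $\Z$, hence small. Its product with $\Z^2$ is small and surjects onto $B_\sigma$, which is therefore $2$-small.

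In general, extend the possibly empty system $\sigma$ to a system $\sigma'$ of $h$ curves. The module $H_1(F(\Sigma\setminus\sigma),F(\Sigma\setminus\sigma'))$ is a quotient of the $H_0$ of the hypersurface where exactly one of $u,v$ lies on $\sigma'\setminus\sigma$. Each component of this hypersurface contains a live loop, obtained by moving that point along its curve. So this module lies in $\SC$, and Step 1 follows.

\emph{Step 2: the map $H_k^{U(P)}(\Cut(P))\to H_k(U(P))$ has cokernel in $\SC$ for $k\leq h$.}

We factor it through $H_k^{U(P)}(\Cut(\Sigma))$. The mapping cone of $\Cut(\Sigma)\to\mathrm{pt}$ has no homology below degree $h$, and $B$ acts trivially on it. By Step 1 and Lemma \ref{small}(i), its equivariant homology lies in $\SC$ below degree $h+2$.

For the mapping cone of $\Cut(P)\to\Cut(\Sigma)$ we first take homology of $B$. This gives $\I(\Sigma)$-equivariant coefficient systems $\sigma\mapsto H_q(B,B_\sigma)$ on $\Cut(\Sigma)$, with values in $\SC$ for $q\leq1$. We claim that for all $q$ the natural map
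\begin{equation}\label{local}
H_q(B,B_\sigma)\to\bigoplus_{c\in\sigma}H_q(B,B_c)
\end{equation}
has kernel and cokernel in $\SC$. Indeed, $F(\Sigma\setminus\sigma)=\bigcap_cF(\Sigma\setminus c)$. By Mayer--Vietoris and the Thom isomorphism, the defect of \eqref{local} is measured by the homology of the loci where $u$ and $v$ lie on two different curves of $\sigma$. These loci are tori containing a live loop, so their homology lies in $\SC$.

The chain complex of $\Cut(\Sigma)$ with coefficients in the right hand side of \eqref{local} is a direct sum over the vertices $c$. The summand for $c$ is the reduced chain complex of $\Lk(c)=\Cut(\Sigma\setminus c)$, shifted up by one and tensored with $H_q(B,B_c)$. It has no homology below degree $h-1$. Only $q\geq2$ matters, so the equivariant homology of the second mapping cone lies in $\SC$ below degree $h+1$.

\emph{Step 3: the group $U(P)$ is $(h+1)$-small.}

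By Step 2 it suffices to prove that the stabilizer of a system $\sigma$ of $m$ curves in $P$ is $(h-m+2)$-small. If $m=h$, it has the $2$-small normal subgroup $B_\sigma$. If $m<h$, let $P'=P\setminus\sigma$, which has genus $h-m$. The braid $f$ which moves $u$ around one of the new boundary circles lies in $Z(P')$ and is live. Now apply Theorem \ref{centre} and Remark \ref{use}.

Finally we return to \eqref{HS}. By Lemma \ref{spread}, applied with the zero class, $H$ is locally finite on every finitely generated equivariant module in $\SC$. This applies to $\HH_0$ and $\HH_1$ by Step 1, which takes care of the rows $q\leq1$. If $q\geq2$ and $j+q\leq h$, it applies to $E^\infty_{j,q}$ by Proposition \ref{tool} and Step 3.
\end{proof}

\section{Closed surfaces}

\subsection{The complex of cycles}

Let $S$ be closed of genus $g\geq2$, and let $x\in H_1(S)$ be primitive. We recall the complex $\B$ of \citep{bbm}, in the form given in \citep{hatchermargalit}. An oriented multicurve is \emph{reduced} if its directed dual graph is strongly connected. The points of $\B$ are the reduced multicurves with positive real weights which represent $x$. Those supported on a given multicurve $\mu$ form the interior of a compact polytope, whose dimension is one less than the number of components of $S\setminus\mu$. The vertices have integer weights, and $\B$ is contractible.

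The \emph{rank} of a cell is the rank of the span of its curves in $H_1(S)$, that is, the first Betti number of the dual graph. Let $\B^{r}$ be the subcomplex of cells of rank at most $r$. Then $\B^1$ is the complex $\C_x$ of curves of class $x$.

\begin{thm}\label{connectivity}
The complex $\B^1$ is $(g-3)$-acyclic, and $\B^2$ is $(g-2)$-acyclic.
\end{thm}

The first assertion is the theorem of \citep{minahan}; see also \citep{gaifullin26c}. Theorem \ref{connectivity} is combinatorial and independent of everything above. We defer its proof to Section \ref{last}.

\subsection{The finiteness theorem}

\begin{thm}\label{main}
Let $g\geq3$, and let $R$ be a coefficient ring for $(\Mod_g,\I_g)$. Then $H_k(\I_g;R)$ is a finitely generated $R$-module for $k\leq g-1$.
\end{thm}

\begin{proof}
By Proposition \ref{tool} with $P=S$, it remains to show that $T_x$ is locally finite over $\I_g$ on $M=H_{g-1}(\I_g;R)$ for every primitive $x$. By Theorem \ref{connectivity}, $M$ is a quotient of $H^{\I_g}_{g-1}(\B^2;R)$.

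The dual graph of a cell of $\B^2$ is a subdivided circle, theta graph or figure eight. In the first case the curves have class $x$. In the second they have classes $a$, $b$, $a+b$ up to sign, with $x\in\Z a+\Z b$, so that $T_x$ is a product of powers of $T_a$, $T_b$ and $T_{a+b}$. In both cases $T_x$ is represented by a multitwist about curves of the cell. It is central in the stabilizer of the cell in $\langle\I_g,T_x\rangle$, so $T_x$ is locally finite on the contribution of these cells.

The remaining cells form disjoint subcomplexes $\C_{a,b}$, where $x$ is a positive combination of $a$ and $b$. The cells of $\C_{a,b}$ are the multicurves made of curves of class $a$ and curves of class $b$, with both classes present. We must show that $T_x$ is locally finite on the image of $H^{\I_g}_{g-1}(\C_{a,b};R)$ in $M$.

The commuting elements $T_a$, $T_b$ and $E=T_{a+b}T_a^{-1}T_b^{-1}$ act on this image, and $T_x$ is a product of their powers. The first two are locally finite, again because they are represented by central twists. It remains to treat $E$. From now on we use equivariant homology for the preimage $G$ of $\langle E\rangle$ in $\Mod_g$, with coefficients in $\RR G$. We let $\SC$ be the class of modules on which $E$ is locally finite over $\I_g$.

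A cell of $\C_{a,b}$ has one piece with four boundary circles, its \emph{core}, of genus $h$ say. The rest of $S$ consists of two surfaces with two boundary circles each, possibly annuli. One has genus $k$ and is bounded by curves of class $a$, and the other has genus $l$ and is bounded by curves of class $b$. We have
$$h+k+l=g-2,$$
and $k$ and $l$ can only decrease on passing to a face. Let $\C'$ and $\C''$ be the subcomplexes where $l\leq g-3$ and $k\leq g-3$, respectively. Since $g\geq3$, they cover $\C_{a,b}$.

Filter $\C'\cap\C''$ by the genus of the core. The cells with a given core $P$ form a chain complex with no homology below degree $k+l$, by Proposition \ref{levels}(iii) and Remark \ref{tubes}. The element $E$ is represented by some $f\in Z(P)$. The subgroup $\langle\I(P),f\rangle$ is $(h+1)$-small, by Theorem \ref{centre} if $h\geq1$ and by Lemma \ref{small}(iv) if $h=0$. By Lemma \ref{small}(i), the equivariant homology of $\C'\cap\C''$ lies in $\SC$ below degree $h+1+k+l=g-1$.

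By Mayer--Vietoris and symmetry, it now suffices to show that the image of $H^G_{g-1}(\C')$ in $M$ lies in $\SC$. Forgetting the curves of class $a$ gives an equivariant map $\C'\to Y$. Here $Y\subset\C_b$ consists of the simplices having a piece $P$ of genus at least $2$ which contains a curve of class $a$. This piece is unique.

Filter $Y$ by the genus $g-1-l$ of $P$. The simplices with a given $P$ form a chain complex with no homology below degree $l$. The element $E$ is represented by some $f\in U(P)$. The image of $\langle\I(P),f\rangle$ consists of all elements of $G$ supported in $P$, so it is normal in the stabilizer of $P$. It is $(g-l)$-small by Theorem \ref{twoboundary} and Remark \ref{use}. Hence $H^G_{g-1}(Y)\in\SC$, and the map from $H^G_{g-1}(\C')$ to $M$ factors through this module.
\end{proof}

\begin{cor}\label{corollary} Let $g\geq3$ and $k\leq g-1$.
\begin{enumerate}[\normalfont(i)]
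\item If $\Gamma\subset\I_g$ has finite index, then $H_k(\Gamma)$ is a finitely generated abelian group.
\item If $\Gamma\lhd\I_g$ and $\I_g/\Gamma$ is virtually nilpotent, then $H_k(\Gamma)$ is a finitely generated $\Z[\I_g/\Gamma]$-module.
\item If $W$ is a finite-dimensional representation of $\I_g$ over a field of characteristic zero, then $H_k(\I_g;W)$ is finite-dimensional.
\end{enumerate}
\end{cor}

\begin{proof}
For a coefficient ring $R$ and a left $R$-module $W$ there is a spectral sequence
$$\mathrm{Tor}^R_p(H_q(\I_g;R),W)\Longrightarrow H_{p+q}(\I_g;W).$$
By Theorem \ref{main}, its terms with $q\leq g-1$ are subquotients of finite powers of $W$.

The group $\I_g$ is finitely generated. So in (i) and (ii), $\Gamma$ contains a term $\Gamma_0$ of the lower central series of a characteristic subgroup of finite index. Take $R=\Z[\I_g/\Gamma_0]$ and $W=\Z[\I_g/\Gamma]$.

In (iii), with $n=\dim W$, let $R$ be the $\Q$-algebra of $\GL_n$-equivariant regular maps from $\Hom(\I_g,\GL_n)$ to $n\times n$ matrices. By Hilbert's finiteness theorem it is a finite module over a finitely generated ring of invariants, hence Noetherian. It is a coefficient ring, with $\rho(\gamma)$ given by evaluation at $\gamma$. Evaluation at the given representation makes $W$ an $R$-module.
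\end{proof}

\section{The acyclicity of the rank two subcomplex}\label{last}

For a space or poset $X$, let $c(X)$ be the least $k$ with $\widetilde H_{k-1}(X)\neq0$. Thus $c(\varnothing)=0$, $c(X)=\infty$ if $X$ is acyclic, and $c(X*Y)\geq c(X)+c(Y)$. We shall use the following standard fact twice.
\begin{itemize}
\item[$(*)$] If a function on a polyhedral complex is affine on cells, then each of its sublevel sets is homotopy equivalent to the largest subcomplex contained in it.
\end{itemize}

\subsection{Independent systems of arcs}

Let $Q$ be a surface with a finite set $\Delta\subset\partial Q$ of coloured points, such that each component carries at least two colours. The intervals into which $\Delta$ divides $\partial Q$ are \emph{edges}. An edge is \emph{impure} if its ends have different colours. Let $K(Q)$ be the complex of systems of arcs which join points of different colours and are not isotopic to edges. Let $V(Q)$ be the quotient of $H_1(Q,\Delta;\Q)$ by the impure edges.

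We use the following theorem of \citep{harer}, in the form proved in \citep[Section 4]{wahl}. Suppose that there are two colours and that $Q$ is connected of genus $h$. Suppose that it has $r$ boundary circles, of which $r'$ meet $\Delta$, and that there are $2l$ impure and $m$ pure edges. Then $K(Q)$ is $(4h+r+r'+l+m-6)$-connected.

\begin{lem}\label{arcs}
For a quotient $V$ of $V(Q)$, let $K(Q,V)\subset K(Q)$ consist of the systems which are linearly independent in $V$. Then $c(K(Q,V))\geq\dim V$.
\end{lem}

\begin{proof}
We first show that $c(K(Q))\geq\dim V(Q)$. We may assume that $Q$ is connected. With two colours, $\dim V(Q)=2h+r+m-2$, plus one if all of $\partial Q$ consists of impure edges. We have $r'+l\geq2$, and $l\geq r'=r$ in the exceptional case. So the quoted theorem gives the claim, except for a bigon, where $V(Q)=0$.

With more colours we use induction on their number. Call one colour red, and let $K_0\subset K$ be the subcomplex spanned by the arcs with a red end. The two-colour case gives $c(K_0(Q))\geq\dim V(Q)$.

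Given a simplex outside $K_0(Q)$, cut $Q$ along those of its arcs which have no red end. Let $\sigma$ be the set of these arcs which border a piece containing a red point. On passing to a face, the union of those pieces can only grow, and we filter by its complexity. The simplices with a given $\sigma$ are the joins of $\sigma$ with simplices of $K_0(Q_i)$, for the components $Q_i$ of $Q\setminus\sigma$ with a red point, and of $K(Q_i)$ for the other components. They contribute to $H_\bullet(K(Q),K_0(Q))$ in degrees at least
$$|\sigma|-1+\sum_i\dim V(Q_i)\geq\dim V(Q)-1.$$
This proves the claim.

For the lemma we use Harer's argument, with induction on the number of arcs in a maximal arc system on $(Q,\Delta)$. Every simplex of $K(Q)$ has a largest face $\sigma$, possibly empty, in which each arc lies in the span of the others in $V$. Its remaining arcs are independent modulo $\sigma$. Filter by $|\sigma|$. A nonempty $\sigma$ contributes to $H_\bullet(K(Q),K(Q,V))$ in degrees at least
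$$|\sigma|-1+c\bigl(K(Q\setminus\sigma,V/\langle\sigma\rangle)\bigr)\geq|\sigma|-1+\dim V-\dim\langle\sigma\rangle\geq\dim V.$$
Together with the first part, this gives the lemma.
\end{proof}

\subsection{Levels of a cobordism}

A \emph{cobordism} is a surface $P$ whose boundary circles are divided into inputs and outputs, with at least one of each on every component. A \emph{level} of $P$ is an isotopy class of subsurfaces $A$ which contain the inputs and avoid the outputs, such that $A$ and $P\setminus A$ are cobordisms. The circles between the two count as outputs of $A$ and inputs of $P\setminus A$. Their number is the \emph{width} of $A$.

The levels form a poset $\LL(P)$, with least element $0$ and greatest element $1$. We have $\LL(P)_{\geq A}=\LL(P\setminus A)$ and $\LL(P\sqcup P')=\LL(P)\times\LL(P')$. Let $\LL_w(P)$ be the subposet of levels of width at most $w$, where $w\geq1$.

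To make an induction possible, we put one or two base points on each input. A component of a level is \emph{active} if it is not an annulus and carries at least two base points. Let $A^\flat\leq A$ be obtained by replacing each inactive component with a collar of its unique input. The operation $\flat$ is monotone and does not increase the width. Put
$$\LL^\flat_w(P)=\{A\in\LL_w(P):A^\flat\neq0\}.$$
If $P$ has more than $w$ inputs, then $\LL^\flat_w(P)=\LL_w(P)$. Otherwise $\LL_w(P)$ contains $0$ and is contractible.

\begin{prop}\label{levels} Let $P$ be connected of genus $h$, with $r$ inputs and $s$ outputs.
\begin{enumerate}[\normalfont(i)]
\item If $P$ has at least two base points, then $c(\LL^\flat_w(P))\geq h+\min(r-1,w)$.
\item If $r>w\geq2$, then $c(\LL_w(P))\geq h+w+1$.
\item If $r=s=1$ and $h\geq1$, then $c(\LL_1(P)\setminus\{0,1\})\geq h-1$.
\end{enumerate}
\end{prop}

Parts (i) and (iii) play the role of the estimates for draining cycles and splitting curves in \citep{minahan}. The additional degree in (ii) is what we need for $\B^2$.

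\begin{proof}
Give all base points different colours. Let $X$ be the complex of nonseparating systems of arcs joining distinct base points. For $\sigma\in X$, let $A(\sigma)$ be a regular neighbourhood of the union of $\sigma$ and the inputs. For a level $A=A^\flat$, put $X_A=\{\sigma:A(\sigma)\leq A\}$.

An arc system is nonseparating exactly when it is independent in $H_1(P,\partial P;\Q)$. If $P\setminus A$ has $k$ components, the arcs in $A$ span a subspace of dimension $-\chi(A)-k+1$. Lemma \ref{arcs}, applied to the active components, gives
\begin{equation}\label{rank}
c(X_A)\geq-\chi(A)-k+1,\qquad c(X)\geq2h+r-1.
\end{equation}

Let $\E$ be any poset of levels $A$ with $A=A^\flat\neq0$. Let $\Xi\subset X\times\E$ be the union of the products of simplices $\sigma\times(A_0<\cdots<A_i)$ with $A(\sigma)\leq A_0$. Put
$$m_1=\min_{A\in\E}\bigl(c(X_A)+c(\E_{>A})\bigr),\qquad m_2=\min_{\sigma\in X}\bigl(|\sigma|-1+c(\E_{\geq A(\sigma)})\bigr).$$
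Filtering by $A_0$, we see that the mapping cone of $\Xi\to\E$ has no homology below degree $m_1$. Filtering by $\sigma$, that of $\Xi\to X$ has none below degree $m_2$. Hence
\begin{equation}\label{basic}
c(\E)\geq\min\bigl(c(X),\,m_1+1,\,m_2\bigr).
\end{equation}

Suppose that $|\sigma|=j$, and that $P_\sigma=P\setminus A(\sigma)$ has genus $h'$ and $r'$ inputs. Then $2h'+r'=2h+r-j$ and $r'\leq r+j$, so $h'\geq h-j$. If each input has only one base point, then the first arc merges two inputs, so that $r'\leq r+j-2$ and $h'\geq h-j+1$.

We prove (i) and (ii) together, by induction on $-\chi(P)$. If $r>w$ we may and do use one base point on each input. Take $\E=\{A\in\LL^\flat_w(P):A=A^\flat\}$, a deformation retract of $\LL^\flat_w(P)$.

\emph{The bound on $m_2$.} We have $\E_{\geq A(\sigma)}\simeq\LL_w(P_\sigma)$. This is contractible if $r'\leq w$, and otherwise the induction hypothesis applies. We get $m_2\geq h+w-1$ in general, $m_2\geq h+w$ if $r>w$, and $m_2\geq h+w+1$ if $r>w\geq2$.

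\emph{The bound on $m_1$.} Let $A\in\E$. Let $Q_1,\ldots,Q_k$ be the components of $Q=P\setminus A$, where $Q_i$ has genus $h_i$ and $r_i$ inputs. Put two base points on each input of $Q$ which borders an active component of $A$, and retain the base points on the other inputs. Each $Q_i$ then has at least two base points, since $P$ is connected and $A\neq0$. Moreover $\E_{>A}\simeq\LL_w^\flat(Q)$. We claim that
\begin{equation}\label{product}
c(\LL^\flat_w(Q))\geq\sum_i(h_i+r_i-1).
\end{equation}

For every $v$, the pair $(\LL_v(Q_i),\LL_v^\flat(Q_i))$ has no homology below degree $h_i+r_i-1$. Indeed, its two terms agree if $v<r_i$, and otherwise this is the induction hypothesis.

The width is additive on $\LL(Q)=\prod\LL(Q_i)$. By $(*)$, we may compute $H_\bullet(\LL_w(Q),\LL^\flat_w(Q))$ using the product cell structure. It is thus the homology of the part of filtration $\leq w$ in the tensor product of the relative chain complexes of the $Q_i$, each filtered by width. The graded pieces of the $i$th factor have no homology below degree $h_i+r_i-1$. As $\LL_w(Q)$ is contractible, \eqref{product} follows.

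Let $A$ have $k_A$ components, total genus $h_A$ and width $u=\sum r_i$. The dual graph of the decomposition $P=A\cup Q$ has first Betti number $\beta=u-k_A-k+1$. We have $h=h_A+\sum h_i+\beta$ and $-\chi(A)=2h_A+r+u-2k_A$. Adding \eqref{rank} and \eqref{product} gives
$$c(X_A)+c(\E_{>A})\geq h+r-1+h_A+\beta.$$
So $m_1\geq h+r-1$.

Now \eqref{basic} proves (i). It also proves (ii), except when $h=0$ and $r=w+1$. In that case, if $s\leq w$ then $\LL_w(P)$ is contractible, and if $s>w+1$ we exchange inputs and outputs.

\emph{The planar case.} There remains $h=0$ and $r=s=w+1=n\geq3$. We must show that $\widetilde H_{n-2}(\LL_w(P))=0$. The simplices of $X$ are forests on the inputs, so all $\E_{\geq A(\sigma)}$ are contractible and $\Xi\simeq X$. Since $m_1\geq n-1$, the map $X\to\LL_w(P)$ given by $\sigma\mapsto A(\sigma)$ is surjective on $\widetilde H_{n-2}$. We show that it is zero there.

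Choose two outputs. Let $X^+\supset X$ consist of the systems each of whose complementary components contains one of them. These are the forests, and the graphs having a single cycle which separates the two outputs. They are the systems independent in the $n$-dimensional quotient of $H_1(P,\text{inputs};\Q)$ by the other outputs. By Lemma \ref{arcs}, $\widetilde H_{n-2}(X^+)=0$.

We extend the definition of $A(\sigma)$ to all arc systems, by adding to the neighbourhood any complementary component which has no output. For a graph with one cycle, $A(\sigma)$ has width at most $n-|\sigma|+2$. This is at most $w$ unless $\sigma$ is a bigon. So our map extends to the face poset $X^\circ$ of $X^+$ with the bigons removed. The group $\widetilde H_{n-2}(X^\circ)$ is generated by the classes $\partial\tau*z$, where $\tau$ is a bigon and $z\in\widetilde H_{n-3}(\Lk\tau)$.

Say that $\tau$ joins the inputs $1$ and $2$. Then $\Lk\tau$ lies in the complex $\Lambda$ of forests which do not cross $\tau$ and have no arc from $1$ to $2$. We have $\Lambda=K(Q,V)$, where $Q$ is the union of the components of $P\setminus\tau$ containing a third input, the points coming from $1$ and $2$ have the same colour, and $V=\widetilde H_0(\text{inputs};\Q)$. Hence $c(\Lambda)\geq n-1$, and $z$ bounds in $\Lambda$.

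Every simplex of $\partial\tau*\Lambda$ is a forest, or has a single cycle, of length at least $3$. So $\sigma\mapsto A(\sigma)$ takes $\partial\tau*\Lambda$ into $\LL_w(P)$, and the image of $\partial\tau*z$ vanishes. This completes the proof of (ii).

\emph{Proof of} (iii). Use two base points, $\E=\LL_1(P)\setminus\{0,1\}$, and induction on $h$. For $A\in\E$ of genus $h_A\geq1$ we have $c(X_A)+c(\E_{>A})\geq2h_A+(h-h_A-1)$, so $m_1\geq h$.

Next, $\E_{\geq A(\sigma)}=\LL_1(P_\sigma)\setminus\{1\}$. If $r'=1$, this is contractible unless $j=2h$. If $r'\geq2$, exchanging inputs and outputs turns it into a poset $\LL^\flat_1$, with $c\geq h'$ by (i). So $m_2\geq h-1$, and \eqref{basic} applies.
\end{proof}

\begin{rem}\label{tubes}
Call a connected cobordism with one input and one output a \emph{tube}. Consider the ways of cutting a tube of genus $h$ into $p$ consecutive tubes of positive genus. Placed in degree $p$, they form a chain complex whose differential erases a curve. For an annulus this complex is $\Z$ in degree $0$. Part (iii) says that it has no homology below degree $h$.
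\end{rem}

\subsection{Morse theory on the complex of cycles}

\begin{proof}[Proof of Theorem \ref{connectivity}]
As in \citep{hatchermargalit} and \citep{minahan}, we use the sum of the weights, $W\colon\B\to\mathbf R$. The pieces of a reduced multicurve are cobordisms. One moves inside its cell by assigning a height to each piece, and adding to the weight of each curve the difference of the heights on its two sides. So $W$ is constant on the cell exactly when every piece has as many inputs as outputs. We call such a cell \emph{balanced}. On any cell, $W$ attains its maximum along a balanced face, the \emph{top face}, and this maximum is a positive integer.

The pieces of a balanced cell are tubes and \emph{cores}, a core being a piece $P_i$ with $n_i\geq2$ inputs. Let $h_i$ be the genus of $P_i$, and let $t$ be the total genus of the tubes. Then
\begin{equation}\label{count}
\text{rank}=1+\sum_i(n_i-1),\qquad g-1=t+\sum_i(h_i+n_i-1).
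\end{equation}

Let us describe the cells with a given top face. For a piece $P$ with $n$ inputs and $n$ outputs, consider the oriented multicurves which cut $P$ into cobordisms and whose dual graph has no directed cycle. Each gives a polytope: the nonconstant height functions which are nondecreasing along the edges, modulo constants and scaling. These polytopes form a complex $L(P)$. Taking sublevel sets of height functions identifies the order complex of $\LL(P)\setminus\{0,1\}$ with a subdivision of $L(P)$.

The change in $W$ is linear in the height function, and at the vertex $A$ it is the width of $A$ minus $n$. Let $L^-(P)$ be the subcomplex of those polytopes on which the change is everywhere negative. By $(*)$,
$$L^-(P)\simeq\LL_{n-1}(P).$$
For a tube this is empty.

The cells of $\B$ with a given top face now correspond to the choices of a possibly empty cell of $L^-(P_i)$ in each core. Any such choice does give a reduced multicurve, since a directed cut of its dual graph would yield a direction in which $W$ increases.

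When $n_i=2$, the cells of $L^-(P_i)$ consist of curves separating the inputs from the outputs, and adding these does not change the rank. So for $r\leq2$, a cell lies in $\B^r$ if and only if its top face does.

Filter the chain complex of $(\B,\B^r)$ by the maximum of $W$. On passing to a face with the same maximum, the cores of the top face can only grow or merge. So we may filter further by the collection of cores. The subquotient for a fixed collection of $m\geq1$ cores is a tensor product, shifted up by $m-1$. Its factors are the complexes of Remark \ref{tubes} for the tubes between the cores, and the reduced chain complexes of the $L^-(P_i)$, each shifted up by one.

By Proposition \ref{levels}, $c(L^-(P_i))\geq h_i+n_i-1$, and the inequality is strict if $n_i\geq3$. By \eqref{count}, the subquotient has no homology below degree
$$g-2+m+\#\{i:n_i\geq3\}.$$
This is at least $g-1$. It is at least $g$ unless $m=1$ and $n_1=2$, which is the case of rank two. Thus $H_k(\B,\B^1)=0$ for $k\leq g-2$, and $H_k(\B,\B^2)=0$ for $k\leq g-1$. Since $\B$ is contractible, the theorem follows.
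\end{proof}

\begin{rem}\label{nextdegree}
In degree $g$ the last estimate no longer excludes cells of rank three. Theorem \ref{twoboundary} would also be needed in one more degree. We have not been able to treat either point.
\end{rem}

\end{document}
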